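\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\adeg}{\widetilde{\deg}}
\newcommand{\odeg}{\widetilde{\operatorname{odeg}}}
\newcommand{\IP}{\operatorname{IP}}
\newcommand{\OR}{\operatorname{OR}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\acz}{AC$^0$}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\title{Approximate Degree and Depth-Two Networks with Arbitrary Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that approximate degree determines the size of depth-two networks when no bound is placed on the weights of either layer. Compose an $n$-variate Boolean function $f$ with inner product on $b=\Theta(\log n)$ bits. The least number of hidden units with which a one-hidden-layer network approximates the result pointwise is $2^{\Theta(b\cdot\adeg(f))}$. This holds for threshold, ReLU, logistic and $\tanh$ units.

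As our main application, for every $\delta>0$ we obtain a polynomial-size DNF formula on $N$ variables that no such network with fewer than $\exp(\Omega(N^{1-\delta}))$ units approximates, even to error $1-1/N$. Two hidden layers and polynomial size compute the formula exactly, while $2^N$ units in one layer suffice for every function. We also obtain nearly maximal lower bounds for \acz\ against depth-two threshold circuits with arbitrary weights, provided that the values of the top linear form have subexponential range. The proofs rest on a recent theorem of OpenAI about tensors placed in the plane.
\end{abstract}

\section{Introduction}

For $f:\bits^n\to\bits$, let $\adeg_\eps(f)$ be the least degree of a real polynomial that is within $\eps$ of $f$ on every input. One reason to study this quantity is that it transfers to stronger models. Composing $f$ with a small gadget turns a degree lower bound into a lower bound on communication and on the size of depth-two threshold circuits \cite{She11,SZ09}. Bun and Thaler \cite{BT13} took this route to show that \acz\ needs majority-of-threshold circuits of size $\exp(\tilde\Omega(n^{2/5}))$. Later work raised the exponent to $1-\delta$ \cite{BT17,SW19,She22}.

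Each of these circuit lower bounds restricts the weights in one of the two layers. Discrepancy arguments need small weights at the top \cite{She09,BVW07}. Sign-rank arguments need small weights at the bottom \cite{RS10}, and they fail without that assumption \cite{CM18}. When both layers are unrestricted, the bottom gates can have exponential rank and huge top weights can cancel one another. The transfer arguments then give nothing, even if the network's output is close to $\pm1$ everywhere.

In this paper we prove a transfer theorem that assumes nothing about the weights. It shows that a depth-two network approximating a composed function is, up to a constant factor in the exponent, no smaller than the network obtained by expanding an optimal approximating polynomial. Known approximate degree lower bounds thereby become lower bounds on the number of hidden units. In particular, some polynomial-size DNF formulas are almost as hard for these networks as any Boolean function can be.

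\section{Overview of Results and Techniques}

Here we state the results and explain the main ideas. The proofs begin in Section~\ref{sec:prelim}.

\subsection{A Lifting Theorem}

A \emph{depth-two network} of size $s$ with activation $\sigma:\R\to\R$ is a function on $\{0,1\}^N$ of the form
\[
g(x)=w_0+\sum_{k=1}^s w_k\,\sigma(\langle a_k,x\rangle+\theta_k),
\]
where all parameters are arbitrary reals. Call $\sigma$ \emph{elementary} if it is a finite linear combination of functions
\begin{equation}\label{eq:elem}
t\ \longmapsto\ \one[t\in I]\cdot\frac{t^j e^{\lambda t}}{1+\kappa e^{\mu t}},
\end{equation}
where $I$ is an interval, $j\ge0$ is an integer, $\lambda,\mu\in\R$ and $\kappa\ge0$. Examples are the threshold function, ReLU, every piecewise polynomial with finitely many pieces, ELU, the logistic sigmoid, $\tanh$ and SiLU. We regard $\sigma$ as fixed, and implied constants may depend on it.

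For $x,y\in\{0,1\}^b$ let $\IP_b(x,y)=(-1)^{\langle x,y\rangle}$. Write $f\circ\IP_b$ for the function $f(\IP_b(x_1,y_1),\dots,\IP_b(x_n,y_n))$ on $2nb$ bits.

\begin{theorem}\label{thm:main}
There are absolute constants $C,c>0$ with the following property. Let $f:\bits^n\to\bits$ and $0<\eta\le\eps<1$. Suppose that $\adeg_\eps(f)\ge d\ge1$ and $b\ge C\log(2n/d)$. Then every depth-two network $g$ with an elementary activation and $\|g-f\circ\IP_b\|_\infty\le\eps-\eta$ has size $\Omega(\eta^2\,2^{cbd})$.
\end{theorem}

The exponent is optimal up to the constant, for every outer function.

\begin{corollary}\label{cor:tight}
Let $f:\bits^n\to\bits$ be nonconstant and let $b\ge C'\log(2n)$, where $C'$ is an absolute constant. For threshold, ReLU, logistic or $\tanh$ units, the least size of a depth-two network that approximates $f\circ\IP_b$ pointwise to error $1/3$ is $2^{\Theta(b\cdot\adeg_{1/3}(f))}$.
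\end{corollary}

\noindent\textbf{Remark:} We prove Theorem~\ref{thm:main} for a larger class of approximants (Theorem~\ref{thm:lift}). The class includes sums of blocky matrices \cite{HHH23} and of spiky matrices \cite{HMRSS26}, so the same lower bound holds for the approximate versions of blocky rank and spiky rank.

\paragraph{Prior Work on Unrestricted Weights.}
Williams \cite{Wil18} used satisfiability algorithms to prove lower bounds against linear combinations of thresholds and ReLUs. His bounds are fixed polynomials for functions in NP and superpolynomial for larger nondeterministic classes. In early 2026, essentially no superlinear bound was known for an explicit Boolean function \cite{HMRSS26}. Eldan and Shamir \cite{ES16} separated depth two from depth three without weight restrictions, for an oscillating radial function on $\R^n$. The separations of Martens et al.\ \cite{MCPZ13} and Daniely \cite{Dan17} assume bounded weights. For recent bounds on sigmoid networks, see \cite{LRWW26}.

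The situation changed with OpenAI's theory of tensors placed in the plane \cite{Ope26}. Cao, Qi and Wang \cite{CQW26} and Kominers and Thaler \cite{KT26} used it to prove that the Walsh--Hadamard matrix is rigid. Tomar \cite{Tom26} used it to show that inner product and set intersection are not short linear combinations of threshold gates. Labib \cite{Lab26} and Wunderlich \cite{Wun26} used a version that tolerates small errors, for stabilizer rank and for randomized PP protocols respectively.

\paragraph{Comparison to Prior Work.}
The closest lower bound is Tomar's, which concerns exact representation. For \acz\ functions, approximation is a different problem. Set intersection on $N$ pairs of bits, for example, has approximating networks of size $\exp(\tilde O(\sqrt N))$, because OR has approximate degree $O(\sqrt N)$. Theorem~\ref{thm:main} identifies approximate degree as the governing quantity. It also covers sigmoidal units, which do not decompose into a few blocky or spiky matrices in any evident way.

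The closest proof is Wunderlich's. From it we take the passage from a diagonal operator to a swap (Lemma~\ref{lem:lower}), a cutoff on multiplicities in tensor powers (Lemma~\ref{lem:cutoff}), and most of the routing estimates in Lemma~\ref{lem:routing}, which parallel those of \cite{KT26,CQW26}. He removes a denominator $2$-adically and obtains a bound of $2^{\Omega(\ell^{1/4})}$ for inner product on $\ell$ bits. Such a bound is too weak for lifting with small gadgets, which requires an exponent linear in $\ell$. Our main technical step is an exact way to remove the denominators of many sigmoidal units at once while keeping the exponent linear (Proposition~\ref{prop:hadamard}).

\paragraph{Proof Idea.}
Average the network over the inputs on which the gadgets output $z$. This gives a function $P(z)$ that approximates $f$. The Fourier coefficient of $P$ at a set $S$ is controlled by correlations between restrictions of the network and Walsh--Hadamard matrices of order up to $2^{b|S|}$. We prove that a network with few units and bounded \emph{output} has exponentially small correlation with these matrices, whatever its weights (Theorem~\ref{thm:corr}). The high-degree part of $P$ is then negligible, and deleting it leaves a low-degree approximation to $f$.

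For the correlation bound we assign each matrix a \emph{price}, derived from \cite{Ope26}. The price ignores scalar factors and grows only logarithmically with the number of terms in a sum, so the top weights play no role. A bounded matrix that correlates with the Walsh--Hadamard matrix has a high price. A threshold or ReLU unit has a low price, which settles these two cases.

A sigmoidal unit has entries $1/(1+u(x)v(y))$, and its geometric series has infinitely many terms. We insert a formal variable into every denominator and take a large tensor power. On typical entries, one fixed polynomial clears all the denominators, so the series can be truncated with no error at all. The truncation has exponentially high degree. However, every term of the series has rank one, so the degree enters the price only through its logarithm, and with a coefficient that we can make small.

\subsection{Lower Bounds for \acz}

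\subsubsection{DNF Formulas}

\begin{corollary}\label{cor:dnf}
For every $\delta>0$ there is a polynomial-size DNF formula $F:\{0,1\}^N\to\bits$ such that every depth-two network with an elementary activation that approximates $F$ pointwise to error $1-1/N$ has size $\exp(\Omega(N^{1-\delta}))$.
\end{corollary}

A DNF is computed exactly by a polynomial-size threshold or ReLU network with two hidden layers and small integer weights. Every Boolean function is computed with $2^N$ such units in one hidden layer. Corollary~\ref{cor:dnf} is therefore a nearly maximal depth separation on the Boolean cube. A weaker exponential bound holds for a read-once formula.

\begin{corollary}\label{cor:readonce}
Every depth-two network with an elementary activation that approximates $\bigvee_{j=1}^N(x_j\wedge y_j)$ pointwise to error $1/3$ has size $\exp(N^{\Omega(1)})$.
\end{corollary}

\subsubsection{Threshold Circuits}

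A depth-two threshold circuit outputs the sign of a depth-two network $g$ with threshold units, where $g$ is nowhere zero. Define its \emph{range} as $\Lambda=\max_x|g(x)|/\min_x|g(x)|$. A majority-of-threshold circuit of size $s$ has range $O(s)$. A circuit of small range, however, may have arbitrarily large weights in both layers.

\begin{corollary}\label{cor:thr}
Fix $\delta>0$.
\begin{enumerate}
\item There is a function on $N$ variables in \acz\ for which every depth-two threshold circuit of size $s$ and range $\Lambda$ has $s\Lambda\ge\exp(\Omega(N^{1-\delta}))$.
\item There is a polynomial-size depth-three circuit for which $s\Lambda\ge\exp(\Omega(N^{1/2-\delta}))$.
\end{enumerate}
The same bounds hold for the sign of a network with any elementary activation.
\end{corollary}

The second part uses the hardness amplification theorem of \cite{BT13}.

\subsection{Discussion}

Two central questions are not settled here. We do not improve the $\Omega(n^{1-\delta})$ lower bound on the approximate degree of \acz. We also do not prove an exponential lower bound for \acz\ against depth-two threshold circuits of unrestricted range, since our correlation bound is relative to $\max|g|$. In addition, our constants are very small, so we do not obtain the natural bound $\exp(\Omega(\sqrt N))$ in Corollary~\ref{cor:readonce}.

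All of our lower bounds depend on Theorem~\ref{thm:planar}, a result from 2026 preprints that we use as a black box.

\subsection{Paper Roadmap}

Section~\ref{sec:prelim} collects the cited results and converts networks into matrices. Section~\ref{sec:corr} proves the correlation bound, and Section~\ref{sec:lift} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:tight}. Section~\ref{sec:acz} derives the bounds for \acz. Section~\ref{sec:apps} gives an application to learning. The routing estimates are proved in Appendix~\ref{app:routing}.

\section{Preliminaries}\label{sec:prelim}

An output of $-1$ means true. Logarithms are to base two. For matrices, $A\odot B$ is the entrywise product, $\|A\|_\infty$ is the largest absolute value of an entry, $\|A\|_F$ is the Frobenius norm, and $\E[A]$ is the average entry. The Walsh--Hadamard matrix $H_\ell$ has entries $\IP_\ell(x,y)$. Thus $H_{\ell t}=H_\ell^{\otimes t}$.

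\subsection{Polynomial Approximations}

For any two constants $\eps,\eps'\in(0,1)$, the quantities $\adeg_\eps(f)$ and $\adeg_{\eps'}(f)$ agree up to a constant factor. The threshold degree $\deg_\pm(f)$ is the least degree of a polynomial that has the sign of $f$ everywhere. It is at most $\adeg_\eps(f)$ for each $\eps<1$. The one-sided approximate degree $\odeg_\eps(f)$ is defined like $\adeg_\eps(f)$, except that on true inputs the polynomial need only be at most $-1+\eps$.

\begin{fact}\label{fact:deg}
Fix $\delta>0$.
\begin{enumerate}
\item \textup{\cite{NS94}} $\adeg_{1/3}(\OR_n)=\Theta(\sqrt n)$.
\item \textup{\cite{She22}} There is a polynomial-size constant-width DNF $f$ on $n$ variables with $\adeg_{1-2/n^2}(f)=\Omega(n^{1-\delta})$. There is a polynomial-size constant-width CNF $h$ on $n$ variables with $\odeg_{1/2}(h)=\Omega(n^{1-\delta})$.
\item \textup{\cite{SW19}} There is an $f$ in \acz\ with $\deg_\pm(f)=\Omega(n^{1-\delta})$.
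\item \textup{\cite[Theorem 1]{BT13}} If $\odeg_{1/2}(h)>d$, then $\adeg_{1-2^{-t}}(\OR_t(h,\dots,h))>d$.
\end{enumerate}
\end{fact}

\subsection{Networks as Sums of Atoms}

A matrix is \emph{blocky} if it has the form $B(x,y)=\one[\phi(x)=\psi(y)]$ for some maps $\phi,\psi$. Kronecker products of blocky matrices are blocky. An \emph{atom} is a matrix
\[
A(x,y)=B(x,y)\,\frac{\alpha(x)\beta(y)}{1+u(x)v(y)},
\]
where $B$ is blocky, $\alpha,\beta$ are real-valued, and $u,v\ge0$. Spiky matrices are the case $u=0$. An atom remains an atom if we scale its rows and columns, or substitute a function of $x$ for $x$ and a function of $y$ for $y$. In particular, submatrices of atoms are atoms.

\begin{lemma}\label{lem:atoms}
A depth-two network of size $s\ge1$ with an elementary activation, on inputs $(x,y)\in\{0,1\}^m\times\{0,1\}^m$, is a sum of $O(sm)$ atoms.
\end{lemma}

\begin{proof}
The constant $w_0$ is an atom. It remains to treat one function \eqref{eq:elem} evaluated at $t=a(x)+a'(y)$.

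For the indicator we use the usual decomposition of a comparison into equalities (cf.\ \cite{HP10}). Given $\theta$, replace the at most $2^{m+1}$ numbers $a(x)$ and $\theta-a'(y)$ by $(m+1)$-bit integers $p(x)$ and $q(y)$, preserving order and ties. Then $\one[p>q]$ is the sum, over the bit positions $i$, of the indicators that $p$ and $q$ agree above position $i$, that $p_i=1$, and that $q_i=0$. Each of these is blocky, and so is $\one[p=q]$. Hence $\one[t\in I]$ is a signed sum of $O(m)$ blocky matrices.

By the binomial theorem, $t^je^{\lambda t}$ is a sum of $j+1$ products $\alpha(x)\beta(y)$. Finally, $\kappa e^{\mu t}=u(x)v(y)$ with $u=\kappa e^{\mu a}$ and $v=e^{\mu a'}$.
\end{proof}

\subsection{Tensors in the Plane}

A \emph{placed tensor} is a complex tensor with one finite-dimensional factor at each of finitely many points of the plane, called sites. In a tensor product, factors at the same site are grouped together. A \emph{wire} with $r$ labels between sites $p$ and $q$ is the tensor $\sum_{i=1}^r e_i\otimes e_i$ with one factor at each of them.

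We use the following form of OpenAI's theorem. Items (P1)--(P3) are the three rules in \cite[Section 3]{Wun26}. Item (P4) is the case $G=0$ of \cite[Lemma 3.1]{Wun26}, which is derived there from Theorems 5.8 and 8.1 of the first manuscript in \cite{Ope26}.

\begin{theorem}[\cite{Ope26,Wun26}]\label{thm:planar}
There is a function $\cP$ from placed tensors to $\R\cup\{-\infty\}$ with the following properties.
\begin{description}
\item[(P1)] A wire with $r$ labels between $p$ and $q$ has value $\|p-q\|_2\log r$. Also, $\cP(T\otimes T')\le\cP(T)+\cP(T')$.
\item[(P2)] Applying a linear map at each site does not increase $\cP$. Multiplying by a nonzero scalar or adjoining a one-dimensional factor does not change it. The zero tensor has value $-\infty$.
\item[(P3)] Let $T_1,\dots,T_q$ have the same format, on sites whose convex hull has semiperimeter $\Delta>0$. Then $\cP(\sum_iT_i)\le\max_i\cP(T_i)+\Delta\log q$.
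\item[(P4)] Let $\ell\ge1$ and $0<w\le1$, and let $Y_\ell$ be the operator $e_x\otimes e_y\mapsto e_y\otimes e_x$ for $x,y\in\{0,1\}^\ell$. Place its inputs at the upper corners of a rectangle of height $3$ and width $w$, and its outputs at the corresponding lower corners, so that $Y_\ell$ consists of two diagonal wires. If $X$ has the same format, has entries in $2^{-6\ell}\Z$, and satisfies $\|X-Y_\ell\|_F\le\|Y_\ell\|_F/64$, then
\[
\cP(X)\ge2\ell\sqrt{9+w^2}-32.
\]
\end{description}
\end{theorem}

For a matrix $M$, let $\mathcal C(M)$ be the diagonal operator $e_x\otimes e_y\mapsto M(x,y)\,e_x\otimes e_y$. Place it on an axis-parallel rectangle of height $1$ and width $w$, with inputs on top, outputs below, and $x$ on the left. The \emph{price} $\pi_w(M)$ is the supremum of $\cP(\mathcal C(M))$ over all translates of the rectangle. By (P2), the price is unchanged if we permute rows or columns or scale them by nonzero numbers.

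\begin{lemma}\label{lem:routing}
Let $0<w\le1$, and let $M$ be a $2^k\times2^k$ matrix.
\begin{enumerate}
\item[(a)] $\pi_w(\sum_{i=1}^qM_i)\le\max_i\pi_w(M_i)+2\log q$, and $\pi_w(M\otimes M')\le\pi_w(M)+\pi_w(M')$.
\item[(b)] If $R$ has rank at most $r$, then $\pi_w(M\odot R)\le\pi_w(M)+w\log r$.
\item[(c)] If $M$ is blocky, then $\pi_w(M)\le2k+2+4\log(k+1)$.
\item[(d)] For every $M$, $\pi_w(M)\le2k+kw^2$.
\item[(e)] If $M$ has at most $2^{2k-\kappa}$ nonzero entries, then $\pi_w(M)\le2k-\kappa/2+2kw^2$.
\end{enumerate}
\end{lemma}

Appendix~\ref{app:routing} proves Lemma~\ref{lem:routing} from (P1)--(P3).

\section{A Correlation Bound for Sums of Atoms}\label{sec:corr}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:corr}
There are absolute constants $C_0\ge1$ and $c_0\in(0,1)$ such that every $2^\ell\times2^\ell$ matrix $g$ that is a sum of $s\ge1$ atoms satisfies
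\[
\bigl|\E[g\odot H_\ell]\bigr|\le C_0\sqrt s\;2^{-c_0\ell}\,\|g\|_\infty.
\]
\end{theorem}

\subsection{Correlation Forces a High Price}

For $\xi,\zeta\in\mathbb F_2^\ell$, the \emph{signed translate} of a matrix $W$ is
\[
(T_{\xi,\zeta}W)(x,y)=(-1)^{\langle\xi,y\rangle+\langle x,\zeta\rangle+\langle\xi,\zeta\rangle}\,W(x+\xi,y+\zeta).
\]
Signed translation preserves the price and sends atoms to atoms. It was used for self-reduction by Alman and Williams \cite{AW17}.

\begin{lemma}\label{lem:translates}
Let $\ell\ge1$ and $\|W\|_\infty\le1$. Suppose that $\mu=\E[W\odot H_\ell]$ satisfies $|\mu|\ge\gamma>0$. Then there are $q\le2^{20}\ell/\gamma^2$ signed translates $W_1,\dots,W_q$ of $W$ such that
\[
\Bigl\|\frac1{q\mu}\sum_{i=1}^qW_i-H_\ell\Bigr\|_\infty\le\frac1{400}.
\]
\end{lemma}

\begin{proof}
We have $H_\ell(x,y)\,(T_{\xi,\zeta}W)(x,y)=(W\odot H_\ell)(x+\xi,y+\zeta)$. So each entry of a uniformly random signed translate lies in $[-1,1]$ and has mean $\mu H_\ell(x,y)$. Take $q=\lfloor2^{20}\ell/\gamma^2\rfloor\ge10^6\ell/\gamma^2$ independent translates. By Hoeffding's inequality, a given entry of their average differs from its mean by more than $\gamma/400$ with probability at most $2e^{-3\ell}$. Since $4^\ell\cdot2e^{-3\ell}<1$, some choice works for all entries.
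\end{proof}

\begin{lemma}\label{lem:lower}
Let $\ell\ge1$ and $0<w\le1$. Let $W$ be a rational matrix with $\|W\|_\infty\le1$ and $|\E[W\odot H_\ell]|\ge\gamma>0$. Then
\[
\pi_w(W)\ge2\ell+\frac{\ell w^2}{10}-4\log\frac1\gamma-2\log\ell-51.
\]
\end{lemma}

\begin{proof}
The matrix given by Lemma~\ref{lem:translates} is rational. Let $D$ be a common denominator of its entries. The dyadic multiples of $D$ are dense in $\R$, and multiplying by one of them that is close to $1$ gives a matrix $M$ with dyadic entries and $\|M-H_\ell\|_\infty\le1/200$. By Lemma~\ref{lem:routing}(a),
\begin{equation}\label{eq:MW}
\pi_w(M)\le\pi_w(W)+40+2\log\ell+4\log(1/\gamma).
\end{equation}

We now follow \cite[Section 6.2]{Wun26}. Let $O=2^{-\ell/2}H_\ell$, an orthogonal matrix, and put
\[
U(M)=(I\otimes O)\,\mathcal C(M)\,(I\otimes O),\qquad U'(M)=(O\otimes I)\,\mathcal C(M)\,(O\otimes I).
\]
By orthogonality of characters, $U(H_\ell)$ acts on basis vectors as $(x,y)\mapsto(x,x+y)$, and $U'(H_\ell)$ acts as $(x,y)\mapsto(x+y,y)$. Hence $U(H_\ell)U'(H_\ell)U(H_\ell)=Y_\ell$.

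Let $X=U(M)U'(M)U(M)$, which has dyadic entries. Each of its three factors is within $1/200$, in operator norm, of the corresponding permutation matrix. So $X$ is within $(1+1/200)^3-1<1/64$ of $Y_\ell$ in operator norm. Since $Y_\ell$ is a permutation matrix, this gives $\|X-Y_\ell\|_F\le\|Y_\ell\|_F/64$.

Choose $\ell'\ge1$ so that the entries of $X$ lie in $2^{-6(\ell+\ell')}\Z$. The tensor $X\otimes Y_{\ell'}$ approximates $Y_{\ell+\ell'}=Y_\ell\otimes Y_{\ell'}$ with the same relative error. By (P1) and (P4),
\[
\cP(X)+2\ell'\sqrt{9+w^2}\ \ge\ \cP(X\otimes Y_{\ell'})\ \ge\ 2(\ell+\ell')\sqrt{9+w^2}-32.
\]

To bound $\cP(X)$ from above, stack three rectangles of height $1$ and put $\mathcal C(M)$ on each. The maps $O$ act at single sites, and composing two operators is a contraction at their shared sites. So (P1) and (P2) give $\cP(X)\le3\pi_w(M)$. Since $\sqrt{9+w^2}\ge3+w^2/6.2$ for $w\le1$, we obtain $\pi_w(M)\ge2\ell+\ell w^2/10-11$. Combine this with \eqref{eq:MW}.
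\end{proof}

\noindent\textbf{Remark:} For sums of $s$ spiky matrices, and hence for threshold and ReLU networks, Theorem~\ref{thm:corr} already follows. Parts (a)--(c) of Lemma~\ref{lem:routing} give $\pi_1(g)\le2\ell+2\log s+O(\log\ell)$, and we compare this with Lemma~\ref{lem:lower} after making the parameters rational. The rest of this section handles denominators.

\subsection{A Cutoff on Multiplicities}

Let $\Omega$ be an alphabet of $m$ letters, let $K\ge2$ be an integer, let $t$ be a positive multiple of $m$, and put $h=Kt/m$. For a word $z\in\Omega^t$, let $\Gamma(z)=1$ if no letter occurs in $z$ more than $h$ times, and $\Gamma(z)=0$ otherwise. The next lemma is a variant of \cite[Lemma 4.1]{Wun26}.

\begin{lemma}\label{lem:cutoff}
There are functions $G_I:\Omega^t\to\Z$, for $I\subseteq[t]$, such that $G_I$ depends only on the positions in $I$, and the sum $\Gamma_0=\sum_{|I|\le t/40}G_I$ satisfies
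\[
\Pr_{z\in\Omega^t}[\Gamma(z)\ne\Gamma_0(z)]\le4^tK^{-t/40}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma_I(z)$ indicate that no letter occurs more than $h$ times among the positions in $I$. Put $G_I=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}\Gamma_{I'}$. M\"obius inversion gives $\Gamma=\sum_{I\subseteq[t]}G_I$.

Suppose that $i\in I$ and that the letter $z_i$ occurs at most $h$ times in $I$. Then $\Gamma_{I'}(z)=\Gamma_{I'\cup\{i\}}(z)$ for all $I'\subseteq I\setminus\{i\}$, so $G_I(z)=0$. Thus $G_I(z)\ne0$ implies that at most $t/h=m/K$ distinct letters occur in $I$.

If $\Gamma(z)\ne\Gamma_0(z)$, it follows that there are a set $I$ of more than $t/40$ positions and a set $A$ of at most $m/K$ letters with $z_i\in A$ for all $i\in I$. For fixed $I$ and $A$ this has probability at most $K^{-t/40}$. There are at most $2^t2^m\le4^t$ choices of the pair.
\end{proof}

\subsection{Removing the Denominators}

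\begin{proposition}\label{prop:hadamard}
Let $\ell\ge1$. If $M$ is a sum of $s$ atoms and $\|M-H_\ell\|_\infty\le1/2$, then $\log s\ge2^{-32}\ell-5$.
\end{proposition}

\begin{proof}
Let the $k$th atom have data $B_k,\alpha_k,\beta_k,u_k,v_k$. Keeping $B_k$ fixed, perturb the other four functions to take rational values, with $u_k,v_k\ge0$. We may do this so that all entries of $M\odot H_\ell$ lie in $[1/4,2]$. Set
\[
w=2^{-13},\qquad\log K=\lceil160\,\ell w^2\rceil+80.
\]
Let $\Omega$ be the set of the $m=4^\ell$ pairs $(x,y)$, and let $t$ tend to infinity through multiples of $m$. The notation $o(t)$ refers to this limit, with $M$ fixed. A word $z=((x_1,y_1),\dots,(x_t,y_t))$ indexes an entry of a $2^{\ell t}\times2^{\ell t}$ matrix. With $h$ and $\Gamma$ as above, define
\[
W=2^{-t}\,\Gamma\odot M^{\otimes t}.
\]
We bound the price of $W$ from both sides.

\paragraph{The lower bound.}
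The matrix $W$ is rational and $\|W\|_\infty\le1$. Entrywise, $W\odot H_{\ell t}\ge8^{-t}\,\Gamma$. Each letter is expected to occur $t/m\le h/2$ times, so $\E[\Gamma]\ge1/2$ for large $t$. Lemma~\ref{lem:lower} with $\gamma=2^{-3t-1}$ gives
\begin{equation}\label{eq:low}
\pi_w(W)\ge2\ell t+\frac{\ell tw^2}{10}-12t-o(t).
\end{equation}

\paragraph{An exact truncation.}
For a letter $\omega=(x,y)$ and a variable $\tau$, put
\[
M_\tau(\omega)=\sum_{k=1}^sB_k(\omega)\frac{\alpha_k(x)\beta_k(y)}{1+\tau u_k(x)v_k(y)},\qquad
D_\omega(\tau)=\prod_{k=1}^s\bigl(1+\tau u_k(x)v_k(y)\bigr).
\]
Both $D_\omega(\tau)$ and $D_\omega(\tau)M_\tau(\omega)$ are polynomials of degree at most $s$. Let
\[
Q(\tau)=\prod_{\omega\in\Omega}D_\omega(\tau)^h,\qquad J=shm=sKt.
\]
The polynomial $Q$ does not depend on the word, and $Q(1)\ge1$.

Suppose that $\Gamma(z)=1$. Then each position $i$ can be matched to its own factor $D_{z_i}$ of $Q$. So $Q(\tau)\prod_iM_\tau(z_i)$ is a product of $hm$ polynomials of degree at most $s$, and it equals its Taylor polynomial of order $J$ at $\tau=0$. Let $q_j$ be the sum of the coefficients of $Q$ in degrees $0,\dots,J-j$. Evaluating the Taylor polynomial at $\tau=1$ gives
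\[
Q(1)\prod_{i=1}^tM(z_i)=\sum_{j=0}^Jq_j\cdot[\tau^j]\prod_{i=1}^tM_\tau(z_i),
\]
where $[\tau^j]$ extracts a Taylor coefficient.

Now expand each denominator as a geometric series. For $\mathbf k\in[s]^t$, define $B_{\mathbf k}=B_{k_1}\otimes\dots\otimes B_{k_t}$ and
\[
R_{\mathbf k}(z)=\frac1{Q(1)}\sum_{\substack{j_1,\dots,j_t\ge0\\ j_1+\dots+j_t\le J}}q_{j_1+\dots+j_t}\prod_{i=1}^t\alpha_{k_i}(x_i)\beta_{k_i}(y_i)\bigl(-u_{k_i}(x_i)v_{k_i}(y_i)\bigr)^{j_i}.
\]
We have shown that
\begin{equation}\label{eq:trunc}
\Gamma\odot M^{\otimes t}=\Gamma\odot V,\qquad\text{where }V=\sum_{\mathbf k\in[s]^t}B_{\mathbf k}\odot R_{\mathbf k}.
\end{equation}
Every summand of $R_{\mathbf k}$ has rank at most one. Therefore
\begin{equation}\label{eq:rank}
\operatorname{rank}R_{\mathbf k}\le\binom{J+t}{t}\le\bigl(e(sK+1)\bigr)^t\le(4sK)^t.
\end{equation}

\paragraph{The upper bound.}
By \eqref{eq:trunc} and Lemma~\ref{lem:cutoff},
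\begin{equation}\label{eq:decomp}
2^tW=\sum_{|I|\le t/40}\ \sum_{\mathbf k\in[s]^t}G_I\odot B_{\mathbf k}\odot R_{\mathbf k}\ +\ (\Gamma-\Gamma_0)\odot V.
\end{equation}
After reordering positions, $G_I\odot B_{\mathbf k}$ is the Kronecker product of some matrix on the positions in $I$ with a blocky matrix on the other positions. Parts (a), (c) and (d) of Lemma~\ref{lem:routing} bound its price by $2\ell t+\ell|I|w^2+o(t)$. By part (b) and \eqref{eq:rank}, each term of the double sum has price at most
\[
2\ell t+\frac{\ell tw^2}{40}+wt\log(4sK)+o(t).
\]

The last term of \eqref{eq:decomp} is nonzero on at most a $2^{-\kappa}$ fraction of the entries, where $\kappa=t(\frac1{40}\log K-2)\ge4\ell tw^2$. By part (e), its price is at most $2\ell t$. There are at most $(2s)^t+1$ terms in all, so part (a) gives
\begin{equation}\label{eq:up}
\pi_w(W)\le2\ell t+\frac{\ell tw^2}{40}+wt\log(4sK)+2t\log(2s)+o(t).
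\end{equation}

\paragraph{Comparing the bounds.}
Since $160w\le1/40$ and $83w\le1$,
\[
w\log(4sK)\le w\,(83+\log s+160\,\ell w^2)\le1+\log s+\frac{\ell w^2}{40}.
\]
Combine \eqref{eq:low} with \eqref{eq:up}, divide by $t$, and pass to the limit. The result is $\ell w^2/20\le15+3\log s$. Hence $\log s\ge2^{-26}\ell/60-5\ge2^{-32}\ell-5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
The case $\ell=0$ is trivial, as is the case of zero correlation. Otherwise, scale $g$ so that $\|g\|_\infty=1$, and let $\gamma=|\E[g\odot H_\ell]|>0$. Lemma~\ref{lem:translates} gives a sum of at most $2^{20}s\ell/\gamma^2$ atoms that is within $1/400$ of $H_\ell$. Proposition~\ref{prop:hadamard} now yields
\[
\gamma^2\le2^{25}\,s\,\ell\;2^{-2^{-32}\ell}.
\]
Since $\ell\,2^{-2^{-33}\ell}\le2^{33}$, the theorem holds with $C_0=2^{29}$ and $c_0=2^{-34}$.
\end{proof}

\section{Lifting Approximate Degree}\label{sec:lift}

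We view $f\circ\IP_b$ as a matrix with rows $(x_1,\dots,x_n)$ and columns $(y_1,\dots,y_n)$. The argument below is the familiar one for block compositions \cite{She11,SZ09}, with Theorem~\ref{thm:corr} in place of a spectral norm bound.

\begin{theorem}\label{thm:lift}
There is an absolute constant $C$ such that the following holds. Let $f:\bits^n\to\bits$, $0<\eta\le\eps<1$, $\adeg_\eps(f)\ge d\ge1$ and $b\ge C\log(2n/d)$. If $g$ is a sum of $s$ atoms and $\|g-f\circ\IP_b\|_\infty\le\eps-\eta$, then $s\ge\eta^2\,2^{c_0bd/2}$.
\end{theorem}

\begin{proof}
We may assume that $d$ is an integer, since rounding it up preserves the hypotheses. Let $(x,y)$ be uniform, write $Z_i=\IP_b(x_i,y_i)$, and let $\rho=\E[Z_i]=2^{-b}$. For $z\in\bits^n$ define
\[
P(z)=\E[g(x,y)\mid Z_1=z_1,\dots,Z_n=z_n].
\]
Then $\|P-f\|_\infty\le\eps-\eta$. Note also that $\|g\|_\infty\le2$.

Conditioning on $Z_i=z_i$ multiplies the uniform measure on $(x_i,y_i)$ by
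\[
\frac{1+z_iZ_i}{1+z_i\rho}=\frac{1-\rho Z_i}{1-\rho^2}+z_i\,\frac{Z_i-\rho}{1-\rho^2}.
\]
The first summand on the right is nonnegative and has mean $1$. Call it $\nu_i$. The Fourier coefficient of $P$ at $S\subseteq[n]$ is
\[
\hat P(S)=(1-\rho^2)^{-|S|}\sum_{T\subseteq S}(-\rho)^{|S\setminus T|}\;\E\Bigl[g\cdot\prod_{i\in T}Z_i\cdot\prod_{i\notin S}\nu_i\Bigr].
\]

Fix all blocks outside $T$. The resulting submatrix of $g$ is a sum of $s$ atoms, and $\prod_{i\in T}Z_i$ is the matrix $H_{b|T|}$. By Theorem~\ref{thm:corr}, their correlation is at most $2C_0\sqrt s\,2^{-c_0b|T|}$ in absolute value. Averaging over the fixed blocks with the density $\prod_{i\notin S}\nu_i$ preserves this bound. Hence
\[
|\hat P(S)|\le2C_0\sqrt s\,\Bigl(\frac{\rho+2^{-c_0b}}{1-\rho^2}\Bigr)^{|S|}\le2C_0\sqrt s\,\bigl(3\cdot2^{-c_0b}\bigr)^{|S|}.
\]

Take $C$ large enough that $2^{c_0b/2}\ge\max\{17n/d,\ 4C_0^2\}$. For $j\ge d$ we have $\binom nj\le(en/d)^j$, and so
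\[
\sum_{|S|\ge d}|\hat P(S)|\le2C_0\sqrt s\,\sum_{j\ge d}\Bigl(\frac{2^{-c_0b/2}}2\Bigr)^j\le2C_0\sqrt s\;2^{-c_0bd/2}.
\]
Deleting these coefficients from $P$ leaves a polynomial of degree less than $d$. Its distance from $f$ must exceed $\eps$, so the last expression exceeds $\eta$. Therefore $s\ge\eta^22^{c_0bd}/(4C_0^2)\ge\eta^22^{c_0bd/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $f$ is nonconstant, so the network has size $s\ge1$. By Lemma~\ref{lem:atoms}, it is a sum of $O(snb)$ atoms. The function $d\mapsto d\log(2n/d)$ is concave and is at least $\log(2n)$ at both ends of $[1,n]$. So $bd\ge C\log(2n)$, and also $b\ge C$. For large enough $C$ these imply $nb\le2^{c_0bd/4}$. Theorem~\ref{thm:lift} now gives the result with $c=c_0/4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
For the lower bound, apply Theorem~\ref{thm:main} with $\eps=2/3$, $\eta=1/3$ and $d=\adeg_{2/3}(f)$.

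For the upper bound, let $d'=\adeg_{1/4}(f)$. An optimal polynomial for $f$ has at most $(n+1)^{d'}\le2^{bd'}$ monomials. After composition with $\IP_b$, each monomial depends on at most $2bd'$ bits, so it is a linear combination of at most $4^{bd'}$ conjunctions. One threshold or ReLU unit computes a conjunction exactly. One logistic or $\tanh$ unit, together with a constant, approximates it as closely as we wish. This gives a network of size at most $8^{bd'}$ and error at most $1/3$. Both $d$ and $d'$ are $\Theta(\adeg_{1/3}(f))$.
\end{proof}

\section{Lower Bounds for \acz}\label{sec:acz}

Throughout this section, $f$ has $n$ variables and $b=\lceil C\log(2n)\rceil$. The composition $f\circ\IP_b$ has $2nb=O(n\log n)$ variables, and we reach other input lengths by adding unused variables. Both $\IP_b$ and its negation have DNFs and CNFs of size at most $4^b=n^{O(1)}$. Consequently, composing a constant-width DNF with $\IP_b$ gives a polynomial-size DNF, and likewise for CNFs.

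\subsection{DNF Formulas}

\begin{proof}[Proof of Corollary~\ref{cor:dnf}]
Let $f$ be the DNF from Fact~\ref{fact:deg}(2), and let $F=f\circ\IP_b$, a polynomial-size DNF on $N=\Theta(n\log n)$ variables. Take $\eps=1-2/n^2$ and $\eta=1/(2N)$. For large $n$ we have $1-1/N\le\eps-\eta$. Theorem~\ref{thm:main} bounds the size from below by
\[
\Omega(N^{-2})\cdot2^{\Omega(n^{1-\delta}\log n)}\ \ge\ \exp(\Omega(N^{1-\delta})).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:readonce}]
Choose the largest $n$ with $n2^b\le N$, so that $n=N^{\Omega(1)}$. The function $\OR_n\circ\IP_b$ is true exactly when there are $i\in[n]$ and $a\in\{0,1\}^b$ such that $x_i=a$ and $\langle a,y_i\rangle$ is odd. It is therefore obtained from the read-once DNF by substituting functions of $x$ for one half of the variables and functions of $y$ for the other half.

A network of size $s$ for the DNF is a sum of $O(sN)$ atoms, and these remain atoms under the substitution. By Theorem~\ref{thm:lift} and Fact~\ref{fact:deg}(1), $sN\ge2^{\Omega(\sqrt n)}$.
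\end{proof}

\subsection{Threshold Circuits}

\begin{proof}[Proof of Corollary~\ref{cor:thr}]
If $g$ has the sign of $F$ everywhere and has range $\Lambda$, then $g/\|g\|_\infty$ approximates $F$ to error $1-1/\Lambda$.

For the first part, take $f$ from Fact~\ref{fact:deg}(3), so that $F=f\circ\IP_b$ is in \acz. Apply Theorem~\ref{thm:main} with $d=\deg_\pm(f)$, $\eta=1/(2\Lambda)$ and $\eps=1-\eta$. It gives $s\Lambda^2=\Omega(2^{cbd})$, and $bd=\Omega(N^{1-\delta})$.

For the second part, let $h$ be the CNF on $m$ variables from Fact~\ref{fact:deg}(2), with $\odeg_{1/2}(h)>d$ for an integer $d=\Omega(m^{1-\delta})$. Let $f=\OR_d(h,\dots,h)$, on $n=dm$ variables. Then $F=f\circ\IP_b$ is an OR of polynomial-size CNFs, and $d=\Omega(N^{1/2-\delta})$. By Fact~\ref{fact:deg}(4), $\adeg_{1-2^{-d}}(f)>d$.

If $\Lambda>2^{d-1}$, we are done. Otherwise apply Theorem~\ref{thm:main} with $\eps=1-2^{-d}$ and $\eta=2^{-d}$. It gives $s=\Omega(2^{(cb-2)d})\ge2^{\Omega(d)}$.
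\end{proof}

\section{An Application to Learning}\label{sec:apps}

The agnostic learning algorithm of Kalai, Klivans, Mansour and Servedio \cite{KKMS08} performs $L_1$ regression over a fixed set of features, usually the low-degree monomials. Its analysis needs the span of the features to approximate the target under the input distribution. One might hope to use far fewer features by replacing monomials with hidden units and allowing unbounded coefficients. For DNFs this is impossible, even if the units are chosen with knowledge of the target.

\begin{corollary}
Let $F$ be the DNF of Corollary~\ref{cor:dnf}, and fix an elementary activation. There is a constant $c'>0$ such that the following holds for large $N$. For every set of at most $\exp(c'N^{1-\delta})$ units, there is a distribution $\mathcal D$ on $\{0,1\}^N$ under which every affine combination $g$ of these units has $\E_{\mathcal D}|g-F|>1-1/N$.
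\end{corollary}

\begin{proof}
By Corollary~\ref{cor:dnf}, the $\ell_\infty$ distance from $F$ to the span of the units and the constant function exceeds $1-1/N$. Linear programming duality gives a function $\psi$ orthogonal to this span, with $\sum_x|\psi(x)|=1$ and $\sum_x\psi(x)F(x)>1-1/N$. For $\mathcal D=|\psi|$ and any $g$ in the span,
\[
\E_{\mathcal D}|g-F|\ge\sum_x\psi(x)\bigl(F(x)-g(x)\bigr)>1-1/N.\qedhere
\]
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:routing}}\label{app:routing}

Each construction below works at every translate of the rectangle. Applying a linear functional at an auxiliary site makes its factor one-dimensional, and (P2) then lets us discard the site.

\paragraph{Part (a).}
The rectangle has semiperimeter $1+w\le2$, so the first claim is (P3). The second follows from (P1), because $\mathcal C(M\otimes M')=\mathcal C(M)\otimes\mathcal C(M')$ after grouping factors by site.

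\paragraph{Part (b).}
Write $R(x,y)=\sum_{j=1}^r\alpha_j(x)\beta_j(y)$. Take the tensor product of $\mathcal C(M)$ with a wire that has $r$ labels and joins the two upper corners. This adds at most $w\log r$. Apply $e_x\otimes e_j\mapsto\alpha_j(x)e_x$ at the upper left corner and $e_y\otimes e_j\mapsto\beta_j(y)e_y$ at the upper right corner. The result is $\mathcal C(M\odot R)$.

\paragraph{Part (c).}
A blocky matrix is a sum of indicators of nonempty rectangles $A\times A'$, whose row sets are pairwise disjoint and whose column sets are pairwise disjoint. Group these rectangles by the pair $(i,j)=(\lceil\log|A|\rceil,\lceil\log|A'|\rceil)$. There are at most $(k+1)^2$ groups, and group $(i,j)$ has at most $2^{k+1-\max(i,j)}$ members.

The operator for one member is a local image of two vertical wires, with $|A|$ and $|A'|$ labels. So its price is at most $i+j$. By part (a), the sum of a group has price at most
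\[
i+j+2\bigl(k+1-\max(i,j)\bigr)\le2k+2.
\]
Summing the groups adds at most $4\log(k+1)$.

\paragraph{Part (d).}
Join each corner to the center by a wire with $2^k$ labels. The total value is at most $2k\sqrt{1+w^2}\le2k+kw^2$. At the center, apply the functional that sends the four labels $(x,y,x',y')$ to $M(x,y)\,\one[x=x',\,y=y']$.

\paragraph{Part (e).}
We may assume that $M\ne0$. Take two sites $p$ and $p'$ on the vertical center line, at heights $3/4$ and $1/4$. Join them by a wire whose labels are the pairs $\omega$ with $M(\omega)\ne0$. Join $p$ to each upper corner, and $p'$ to each lower corner, by a wire with $2^k$ labels.

At $p$ apply the functional $(\omega,x,y)\mapsto M(\omega)\,\one[\omega=(x,y)]$, and at $p'$ apply $(\omega,x,y)\mapsto\one[\omega=(x,y)]$. This produces $\mathcal C(M)$. The wires have total value at most
\[
\frac{2k-\kappa}2+4k\sqrt{\frac1{16}+\frac{w^2}4}\ =\ k-\frac\kappa2+k\sqrt{1+4w^2}\ \le\ 2k-\frac\kappa2+2kw^2.\qed
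\]

\end{document}
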